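\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{namedthm}{Theorem}
\newtheorem*{quest}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\newcommand{\Oo}{\mathscr{O}}
\newcommand{\Dd}{\mathscr{D}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Aa}{\mathscr{A}}
\newcommand{\Bb}{\mathscr{B}}
\newcommand{\Ss}{\mathscr{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ob}{\mathrm{ob}}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\Ver}{\mathrm{Ver}}
\DeclareMathOperator{\Bock}{Bock}
\DeclareMathOperator{\dlog}{dlog}
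\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\title{Non-formality of the de Rham algebra modulo large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the de Rham complex of a fixed smooth projective variety in characteristic zero can fail to be formal, as a sheaf of associative DG-algebras, modulo all but finitely many primes. This happens for the compactified moduli spaces of abelian varieties of dimension $g\ge4$ with level $N\ge 3$, at every prime not dividing $N$. For certain Shimura surfaces it happens at half of the primes. In these examples the Azumaya algebra of differential operators does not split on the $p$-th infinitesimal neighbourhood of the zero section. We also give an explicit cocycle for the obstruction, and deduce a criterion for formality in any dimension.
\end{abstract}

\maketitle
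\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and put $W:=W(k)$ and $W_2:=W/p^2$.
If $X$ is a smooth $k$-variety with absolute Frobenius $F$, its \emph{de Rham algebra} $\dR_X:=F_*\Omega^\bullet_X$ has two basic properties:
\begin{itemize}
\item[1.] it is a sheaf of DG $\Oo_X$-algebras, because $d(f^p\alpha)=f^pd\alpha$;
\item[2.] the Cartier operator is an isomorphism of graded $\Oo_X$-algebras
\begin{align}\label{cartier}
C:\mathscr{H}^\bullet(\dR_X)\xrightarrow{\ \sim\ }\Omega^\bullet_X.
\end{align}
\end{itemize}
Suppose that $X$ lifts to $W$ together with a lift $\varphi$ of $F$. Then the formula
\begin{align}\label{mazur}
\alpha\mapsto p^{-i}\varphi^*\alpha,\qquad \alpha\in\Omega^i_X,
\end{align}
defines a quasi-isomorphism of DG-algebras $(\Omega^\bullet_X,0)\to\dR_X$. In particular $\dR_X$ is \emph{formal}.

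The situation is different when only $X$ lifts. The maps (\ref{mazur}) then exist only locally. To glue them as maps of algebras one needs an infinite system of higher homotopies, whatever the dimension of $X$ is.

We recall the history of the problem. In 1975, Deligne, Griffiths, Morgan and Sullivan \cite{DGMS} showed that on a compact K\"ahler manifold Hodge theory has a multiplicative refinement: the algebra of differential forms is formal. In 1987, Deligne and Illusie \cite{DI} found the counterpart of the Hodge decomposition in characteristic $p$. If $X$ lifts to $W_2$ and $\dim X<p$, then $\dR_X$ is formal \emph{as a complex}. In 2007, Ogus and Vologodsky \cite{OV} extended this to modules with connection. They used the Azumaya algebra $\Dd_X$ of differential operators on the cotangent bundle \cite{BMR}, and showed that a lifting splits it on the $(p-1)$-st infinitesimal neighbourhood of the zero section. They also proved that it splits on the whole formal neighbourhood when $X$ is an abelian variety, and constructed a liftable surface for which it does not. As we will see, splitting on the formal neighbourhood is the same as formality of the algebra $\dR_X$. In 2023, Petrov \cite{Pet} constructed liftable varieties of dimension $p+1$ for which $\dR_X$ is not even formal as a complex. He also showed that $\dR_X$ is formal as an $E_\infty$-algebra only if $F$ lifts modulo $p^2$. Associative formality is a much weaker condition. For example, it holds for all curves and all abelian varieties (Example \ref{exformal}).

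In the counterexamples of \cite{OV} and \cite{Pet}, the prime is chosen first and the variety is built afterwards. In applications to characteristic zero the order is the opposite one: the variety is given, and finitely many primes can be discarded. This is how the restriction $\dim X<p$ of \cite{DI} becomes harmless. So these examples leave open whether the theorem of Deligne and Illusie is multiplicative for $p\gg0$.

\begin{quest}
Let $\mathscr{X}$ be a smooth projective scheme over a ring of $S$-integers of a number field. Is the de Rham algebra of its fibres of characteristic $p$ formal for all large $p$, or at least for infinitely many $p$?
\end{quest}

We have not found an answer in the literature. The purpose of this paper is to show that both parts have a negative answer.

\subsection{Statement of the results}
For $N\ge3$ we denote by $\Aa_{g,N}$ the moduli scheme, over $\Z[1/N,\zeta_N]$, of principally polarized abelian varieties of dimension $g$ with symplectic level $N$ structure. Our main result is the following.

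\begin{namedthm}[\ref{siegel}]
Let $g\ge4$, and let $Y$ be a geometric fibre of $\Aa_{g,N}$ in any characteristic $p\nmid N$. Then $\Dd_Y$ does not split on the $p$-th infinitesimal neighbourhood of the zero section, and $\dR_Y$ is not formal.
\end{namedthm}

Compactifying, we get a smooth projective scheme of relative dimension $10$ over $\Z[1/3,\zeta_3]$ whose de Rham algebra is not formal at any prime (Corollary \ref{compact}). Theorem \ref{siegel} is deduced from a result in dimension two, which is the lowest possible. In Section \ref{shimura} we attach a smooth projective family of surfaces $\Ss$ to a real quadratic field $K$, a quaternion algebra of discriminant $\Delta$ and a level $N$.

\begin{namedthm}[\ref{surface}]
Let $p\nmid N\Delta$ be inert in $K$, and let $X$ be a connected component of a geometric fibre of $\Ss$ in characteristic $p$. Then $\Dd_X$ does not split on the $p$-th infinitesimal neighbourhood of the zero section, and $\dR_X$ is not formal.
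\end{namedthm}

In particular, the order $p-1$ in the splitting of Ogus and Vologodsky cannot be improved by taking $p$ large.

The proofs rest on a description of the obstruction. First we use the cobar construction to show that $\dR_X$ is formal if and only if $\Dd_X$ splits on the formal neighbourhood of the zero section (Theorem \ref{criterion}). Now suppose that $X$ has a formal lifting $\tilde X$ over $W$. Let $\ob\in H^1(X,F^*T_X)$ be the obstruction to lifting $F$ modulo $p^2$, let $\kappa:F^*T_X\to S^pT_X$ be the $p$-th power map, and let $\Bock$ be the Bockstein map defined by $\tilde X$.

\begin{namedthm}[\ref{orderp} and \ref{positive}]
The algebra $\Dd_X$ splits on the $p$-th infinitesimal neighbourhood of the zero section if and only if there is $\xi\in H^1(X,T_X)$ such that
\begin{align*}
\Bock\big(\kappa(\ob+F^*\xi)\big)=0\quad\text{in }H^2(X,S^pT_X).
\end{align*}
Moreover, if $H^2(\tilde X,S^{pm}T_{\tilde X})$ is torsion free for every $m\ge1$, then $\dR_X$ is formal.
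\end{namedthm}

On the surfaces of Theorem \ref{surface}, the class $\ob$ comes from the rational curves that make up the non-ordinary locus. Its Bockstein is non-zero because these curves do not lift modulo $p^2$.

\subsection*{Recent related works}
A Bockstein of the class $\ob$ first appeared in Petrov's formula \cite{Pet} for the obstruction to decomposing $\tau^{\le p}\dR_X$, and Theorem \ref{orderp} is an analogue of that formula. Petrov's class lies in $H^{p+1}(X,\Lambda^pT_X)$, which vanishes for a fixed variety and large $p$, whereas ours lies in an $H^2$. Other refinements of \cite{DI} at the level of complexes are in \cite{AS}, and an approach to \cite{OV} through the de Rham stack is in \cite{Ter}. The link between formality of the complex $\dR_X$ and splittings of $\Dd_X$ near the zero section is studied in \cite{ACH}. Theorem \ref{criterion} is a multiplicative version of it.

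The geometry in Lemma \ref{curves}(1) was found by Bachmat and Goren \cite{BG} for Hilbert modular surfaces. The idea of testing statements about almost all primes on such surfaces at inert primes goes back to Ekedahl, Shepherd-Barron and Taylor, who used it for questions of positivity; see \cite{Lang}.

\section{Background}

In this section we set up the notation and describe splittings of $\Dd_X$ by cocycles, following \cite[Section 4]{OV}. Varieties are smooth, separated and of finite type over $k$. Since $k$ is perfect, we identify $X$ with its Frobenius twist as a scheme. \v{C}ech cochains refer to a finite ordered affine cover $\{U_a\}$, and $\delta$ is the \v{C}ech differential.

\begin{defn}[Formality]
The algebra $\dR_X$ is \emph{formal} if it is connected to $(\Omega^\bullet_X,0)$ by a zigzag of quasi-isomorphisms of sheaves of associative DG $\Oo_X$-algebras.
\end{defn}

\subsection{The operator $\psi$}
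Let $V$ be a vector bundle on $X$. We put $I_V:=\prod_{m\ge1}S^mV$, and we call $m$ the \emph{weight}. Tensor products with $I_V$ are completed with respect to the weight. The differential $d$ of $I_V\otimes\dR_X$ is the one given by the canonical connection of $F^*I_V$. On closed $1$-forms we define
\begin{align}\label{psi}
\psi:I_V\otimes F_*\Omega^1_{X,\mathrm{cl}}\to I_V\otimes\Omega^1_X,\qquad
\psi(r\otimes\alpha):=r\otimes C(\alpha)-r^p\otimes\alpha .
\end{align}

Let $\mathbf{V}:=\Spec_X\Sym V$, and let $\hat\Omega^\bullet_{\mathbf V}$ be its de Rham complex, completed with respect to the weight. The map
\begin{align*}
\kappa:I_V\otimes\dR_X\to\hat\Omega^\bullet_{\mathbf V},\qquad \kappa(r\otimes\alpha):=r^p\alpha,
\end{align*}
is injective, multiplies weights by $p$, and commutes with $d$ and with products. In degree zero, its image consists of the functions of positive weight killed by the relative differential of $\mathbf V/X$. For a closed $1$-form $\eta$ we have, inside $\hat\Omega^1_{\mathbf V}$,
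\begin{align}\label{psikappa}
\psi(\eta)=(C_{\mathbf V}-1)\,\kappa(\eta).
\end{align}

\begin{lem}\label{exact}
The sequence
\begin{align*}
1\to 1+I_V\to 1+I_V\otimes F_*\Oo_X\xrightarrow{\dlog} I_V\otimes F_*\Omega^1_{X,\mathrm{cl}}\xrightarrow{\ \psi\ } I_V\otimes\Omega^1_X
\end{align*}
is exact on sections over any affine open subset. The same is true modulo weights $>n$.
\end{lem}

\begin{proof}
The kernel of $d$ on $F_*\Oo_X$ is $\Oo_X$, which gives the kernel of $\dlog$. The Cartier operator fixes logarithmic forms, so $\psi\circ\dlog=0$ by (\ref{psikappa}). Suppose that $\psi(\eta)=0$. The component of $\eta$ of lowest weight is killed by $C$, so it equals $dh$ for some $h$ of the same weight. We subtract $\dlog(1+h)$ from $\eta$ and repeat. The product of the factors $1+h$ converges.
\end{proof}

\subsection{Splittings}

\begin{defn}[$\theta$-splitting]\label{splitting}
Let $\theta\in H^0(X,V\otimes\Omega^1_X)$ and $1\le n\le\infty$. A \emph{$\theta$-splitting of order $n$} consists of sections
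\begin{align*}
\eta_a\in\Gamma(U_a,I_V\otimes F_*\Omega^1_{X,\mathrm{cl}}),\qquad g_{ab}\in1+\Gamma(U_{ab},I_V\otimes F_*\Oo_X),
\end{align*}
taken modulo weights $>n$, such that:
\begin{itemize}
\item[S1.] $\psi(\eta_a)=\theta$,
\item[S2.] $\eta_b-\eta_a=\dlog g_{ab}$,
\item[S3.] $g_{ab}\,g_{bc}=g_{ac}$.
\end{itemize}
\end{defn}

These data describe an invertible module over $F^*(\bigoplus_{m\le n}S^mV)$, trivialized modulo $I_V$, with an integrable connection of $p$-curvature $-\theta$. Such a module is trivial on every affine open subset. Hence the existence of a $\theta$-splitting does not depend on the cover.

\begin{rem}\label{azumaya}
By \cite{BMR}, the Frobenius pushforward $\Dd_X$ of the sheaf of crystalline differential operators is an Azumaya algebra of rank $p^{2\dim X}$ over $\Sym T_X$. The centre acts on a module through its $p$-curvature. The algebra $\Dd_X$ splits on the $n$-th infinitesimal neighbourhood of the zero section (the formal one if $n=\infty$) exactly when there is an $\id$-splitting of order $n$, where $\id\in H^0(X,T_X\otimes\Omega^1_X)$.

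Indeed, after the automorphism $-1$ of $T_X$, an $\id$-splitting is a $\Dd_X$-module which is locally free of rank $p^{\dim X}$ on that neighbourhood. Conversely, by Cartier descent such a module can be twisted by a line bundle on $X$ so that it restricts to $F_*\Oo_X$ on the zero section. It is then invertible over $F^*(\bigoplus_{m\le n}S^mT_X)$, by Nakayama's lemma and a comparison of ranks.
\end{rem}

\begin{lem}\label{functorial}
Let $f:X\to Y$ be a morphism of varieties and let $u:f^*T_Y\to V$ be a map of vector bundles. If $Y$ has an $\id$-splitting of order $n$, then $X$ has a $\theta$-splitting of order $n$ for $\theta:=u\circ df:T_X\to V$.
\end{lem}

\begin{proof}
Pull back $\eta_a$ and $g_{ab}$ along $f$, and apply $\Sym u$. Both operations commute with $\dlog$ and with (\ref{psi}).
\end{proof}

\begin{lem}\label{obstruction}
Suppose that $(\eta_a,g_{ab})$ satisfy S1 and S2 in all weights. Then $\beta:=\delta g$ is a $2$-cocycle with values in $1+I_V$. A $\theta$-splitting of order $n$ exists if and only if $\beta$ is, modulo weights $>n$, the coboundary of a cochain with values in $1+I_V$.
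\end{lem}

\begin{proof}
By S2 we have $\dlog\beta=0$, and Lemma \ref{exact} gives the first claim. If $\beta=\delta u$, then $(\eta,gu^{-1})$ is a $\theta$-splitting. Conversely, let $(\eta',g')$ be a $\theta$-splitting. By Lemma \ref{exact} we can write $\eta'_a=\eta_a+\dlog v_a$. Then $u:=g\cdot\delta v\cdot (g')^{-1}$ is killed by $\dlog$, and $\delta u=\beta$.
\end{proof}

\section{Cobar Construction and Formality}

In this section we identify formality of $\dR_X$ with the existence of a splitting of infinite order.

By a \emph{weighted DG-ring} we mean a non-unital DG-ring $\mathsf P=\prod_{m\ge1}\mathsf P_m$, where the $\mathsf P_m$ are subcomplexes and the product is induced by maps $\mathsf P_m\otimes\mathsf P_l\to\mathsf P_{m+l}$. A \emph{Maurer--Cartan element} is an element $x$ of degree one with $dx+x^2=0$. Its component $x_1$ of weight one is closed, and we call $[x_1]\in H^1(\mathsf P_1)$ its \emph{leading class}. We need the following associative form of the Goldman--Millson principle \cite{GM}. It holds in any characteristic, and its proof is in the Appendix.

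\begin{lem}\label{transfer}
Let $f:\mathsf P\to\mathsf Q$ be a morphism of weighted DG-rings which is a quasi-isomorphism in each weight. A class in $H^1(\mathsf P_1)$ is the leading class of a Maurer--Cartan element if and only if its image in $H^1(\mathsf Q_1)$ is.
\end{lem}

\begin{thm}\label{criterion}
The algebra $\dR_X$ is formal if and only if $X$ has an $\id$-splitting of order $\infty$.
\end{thm}

\begin{proof}
Write $T:=T_X$. Let $\Cc$ be the sheaf version of the \v{C}ech complex of $\dR_X$. Its differential is $\delta+(-1)^qd$ in \v{C}ech degree $q$, and its product is
\begin{align*}
(x\cdot y)_{a_0\dots a_{q+r}}=(-1)^{ir}\,x_{a_0\dots a_q}\wedge y_{a_q\dots a_{q+r}},
\end{align*}
where $i$ is the form degree of $x$. The map $\dR_X\to\Cc$ is a quasi-isomorphism of DG $\Oo_X$-algebras.

An element of degree one of $\Gamma(X,I_T\otimes\Cc)$ is a pair $x=(\eta_a,\,g_{ab}-1)$. Since $\eta_a\wedge\eta_a=0$, the three components of $dx+x^2$ are
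\begin{align*}
d\eta_a,\qquad g_{ab}(\eta_b-\eta_a)-dg_{ab},\qquad g_{ab}\,g_{bc}-g_{ac}.
\end{align*}
So $x$ is a Maurer--Cartan element if and only if the $\eta_a$ are closed and S2 and S3 hold.

Suppose first that $x$ is an $\id$-splitting of order $\infty$. Let $\mathrm{Cob}$ be the cobar construction of the coalgebra $\bigoplus_m(S^mT)^\vee$. This is the tensor algebra over $\Oo_X$ on $\bigoplus_{m\ge1}(S^mT)^\vee[-1]$, with the differential dual to the product of $\Sym T$. Morphisms from $\mathrm{Cob}$ to a DG $\Oo_X$-algebra $\Bb$ correspond to Maurer--Cartan elements of $\Gamma(X,I_T\otimes\Bb)$. The elements $\id$ and $x$ therefore give morphisms
\begin{align*}
(\Omega^\bullet_X,0)\longleftarrow\mathrm{Cob}\longrightarrow\Cc .
\end{align*}
The left one is a quasi-isomorphism, because the symmetric algebra is Koszul and its dual is the exterior algebra \cite{Pri}. By S1 in weight one, the right one induces $C^{-1}$ on $\mathscr H^1$. Both cohomology algebras are exterior algebras on $\mathscr H^1$, so it is a quasi-isomorphism too. Hence $\dR_X$ is formal.

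Conversely, suppose that there is a zigzag of quasi-isomorphisms between $(\Omega^\bullet_X,0)$ and $\Cc$. For a DG $\Oo_X$-algebra $\Bb$ we put
\begin{align*}
\mathsf P(\Bb):=\prod_{m\ge1}\mathrm{Tot}\;\Gamma\big(X,\mathscr G^\bullet(S^mT\otimes\Bb)\big).
\end{align*}
Here $\mathscr G^\bullet$ is the cosimplicial Godement resolution and $\mathrm{Tot}$ is the product totalization. With the Alexander--Whitney product, $\mathsf P(\Bb)$ is a weighted DG-ring. The functors $S^mT\otimes-$ and $\Gamma(X,\mathscr G^q(-))$ are exact, so $\mathsf P$ turns our zigzag into a zigzag of weightwise quasi-isomorphisms. The map $\Gamma(X,I_T\otimes\Cc)\to\mathsf P(\Cc)$ is also a weightwise quasi-isomorphism, since $S^mT\otimes\Cc$ is a bounded complex of acyclic sheaves.

The section $\id$ is a Maurer--Cartan element of $\mathsf P(\Omega^\bullet_X,0)$. By Lemma \ref{transfer} we get a Maurer--Cartan element $(\eta_a,g_{ab}-1)$ of $\Gamma(X,I_T\otimes\Cc)$ with the corresponding leading class. All the maps involved commute with restriction to open subsets. So the image of this class in $H^0(X,T\otimes\mathscr H^1(\Cc))$ is the isomorphism $\Omega^1_X\to\mathscr H^1(\Cc)$ induced by the zigzag.

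By S2 and Lemma \ref{exact}, the $\psi(\eta_a)$ glue to a global section of $I_T\otimes\Omega^1_X$, that is, to a map $T\to I_T$. We have just seen that its component of weight one is invertible. It therefore extends to a continuous $\Oo_X$-algebra automorphism $\Theta$ of $\Oo_X\oplus I_T$, and $\psi(\eta_a)=(\Theta\otimes1)(\id)$. The operator $\psi$ commutes with $\Theta$. Applying $\Theta^{-1}$ to $(\eta_a,g_{ab})$, we obtain an $\id$-splitting of order $\infty$.
\end{proof}

\section{Main Construction and Explicit Formulas}\label{main}

In this section $\tilde X$ is a smooth formal scheme over $W$ lifting $X$, $\tilde V$ is a vector bundle on $\tilde X$ lifting $V$, and $\theta\in H^0(X,V\otimes\Omega^1_X)$. We compute the cocycle of Lemma \ref{obstruction}.

For a vector bundle $\tilde L$ on $\tilde X$ with reduction $L$, we denote by $\Bock:H^q(X,L)\to H^{q+1}(X,L)$ the connecting map of $0\to L\to\tilde L/p^2\to L\to0$.

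\subsection{Main Construction}
We choose the cover so that $\tilde V$ is free on each $U_a$. Over $U_a$ we choose a lift $\varphi_a$ of Frobenius on $\Oo_{\tilde X}$. We extend it to $\Sym\tilde V$ by sending the elements of a basis to their $p$-th powers. The derivations $(\varphi_b-\varphi_a)/p$ of $\Oo_X$ form a cocycle, whose class is the obstruction $\ob\in H^1(X,F^*T_X)$ to lifting $F$ modulo $p^2$. We write $\ob_\theta\in H^1(X,F^*V)$ for its image under $F^*\theta$.

\begin{thm}\label{cocycle}
There are $(\eta_a,g_{ab})$ satisfying S1 and S2, and a $2$-cocycle $\tilde\beta$ with values in the sheaf of groups $\mathscr U:=1+\prod_{m\ge1}S^{pm}\tilde V$, such that:
\begin{itemize}
\item[1.] $\tilde\beta$ reduces modulo $p$ to $\beta=\delta g$;
\item[2.] $\tilde\beta^{\,p}$ is the coboundary of a cochain with values in $\mathscr U$;
\item[3.] the component of $g$ of weight one represents $\ob_\theta$, and the component of $\beta$ of weight $p$ represents $\Bock(\kappa(\ob_\theta))$.
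\end{itemize}
\end{thm}

\begin{proof}
\emph{The forms $\eta_a$.} Let $\zeta_a$ be the operator induced by $p^{-1}\varphi_a^*$ on the $1$-forms of $\mathbf V|_{U_a}$. It takes values in closed forms, and satisfies $C_{\mathbf V}\zeta_a=1$ and $\zeta_a(r\alpha)=r^p\zeta_a(\alpha)$. It also preserves $\Omega^1_X$. Hence there is a unique closed $\eta_a$ with
\begin{align*}
\kappa(\eta_a)=\sum_{n\ge1}\zeta_a^n(\theta),
\end{align*}
and $\psi(\eta_a)=\theta$ by (\ref{psikappa}).

\emph{A cochain of Witt vectors.} Let $R=\bigoplus_m R_m$ be the ring of sections of $\Sym\tilde V$ over an intersection of some of the $U_a$. Let $\WW(R)$ be its ring of $p$-typical Witt vectors, with ghost components $w_n$, Frobenius $\mathsf F$ and Verschiebung $\mathsf V$. Since $R$ has no $p$-torsion, a Witt vector is determined by its ghost components. We denote by $\WW_{(m)}$ the group of vectors $(z_0,z_1,\dots)$ with $z_n\in R_{mp^n}$ for all $n$. Equivalently, $w_n(z)\in R_{mp^n}$ for all $n$. Thus
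\begin{align*}
\WW_{(m)}\cdot\WW_{(l)}\subset\WW_{(m+l)},\qquad \WW_{(m)}\cap p\WW(R)=p\WW_{(m)}.
\end{align*}

By Dwork's lemma there are ring homomorphisms $s_a:R\to\WW(R)$ with $w_ns_a=\varphi_a^n$. They have the same zeroth component, so $s_b-s_a=\mathsf V D_{ab}$ for a unique additive map $D_{ab}$. With $t_a:=\mathsf Fs_a$ we get
\begin{align}\label{tD}
w_nt_a=\varphi_a^{n+1},\qquad t_b-t_a=pD_{ab},\qquad D_{ab}+D_{bc}=D_{ac}.
\end{align}
It follows that all the $t_a$ induce the same homomorphism $R/p\to\WW(R)/p$. Moreover $D_{ab}$ induces a derivation along this homomorphism, hence a linear map $\bar D_{ab}:\Omega^1_{R/p}\to\WW(R)/p$.

Over $U_{ab}$ we write $\theta$ as the reduction of a finite sum $\sum_iy_i\,dx_i$, with $y_i\in R_1$ and $x_i\in R_0$. We put
\begin{align*}
G_{ab}:=\sum_it_a(y_i)\,D_{ab}(x_i)\in\WW_{(p)}.
\end{align*}
Modulo $p$ this is $\bar D_{ab}(\theta)$, which is a cocycle by (\ref{tD}). Therefore
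\begin{align}\label{defc}
\delta G=p\,c
\end{align}
for a unique $2$-cocycle $c$ with values in $\WW_{(p)}$.

\emph{The units $g_{ab}$.} Let $E(z)=\exp(\sum_{n\ge0}z^{p^n}/p^n)\in\Z_{(p)}[[z]]$ be the Artin--Hasse series. The formula
\begin{align*}
\mathsf E(z):=\prod_{n\ge0}E(z_n)=\exp\Big(\sum_{n\ge0}\frac{w_n(z)}{p^n}\Big)
\end{align*}
defines a homomorphism from $\WW_{(p)}$ to the sections of $\mathscr U$. By (\ref{tD}),
\begin{align*}
\dlog\mathsf E(G_{ab})&=\sum_{n\ge1}\sum_i p^{-n}\,d\big(\varphi_a^n(y_i)\,(\varphi_b^nx_i-\varphi_a^nx_i)\big)\\
&=\sum_{n\ge1}\sum_i\Big((\varphi_b^nx_i-\varphi_a^nx_i)\,\frac{d\varphi_a^ny_i}{p^n}+\varphi_a^n(y_i)\,\frac{d\varphi_b^nx_i-d\varphi_a^nx_i}{p^n}\Big).
\end{align*}
For $r\in R$, the form $p^{-n}d\varphi_a^n(r)$ is integral and reduces to $\zeta_a^n(dr)$. Since $\varphi_b^nx_i\equiv\varphi_a^nx_i$ modulo $p$, the first summand vanishes modulo $p$. We are left with
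\begin{align}\label{dlogE}
\dlog\mathsf E(G_{ab})\equiv\sum_{n\ge1}(\zeta_b^n-\zeta_a^n)(\theta)=\kappa(\eta_b-\eta_a)\pmod p.
\end{align}
In particular, the reduction of $\mathsf E(G_{ab})$ is killed by the relative differential of $\mathbf V/X$. So it equals $\kappa(g_{ab})$ for a unique $g_{ab}$, and (\ref{dlogE}) is S2.

\emph{The cocycle.} We put $\tilde\beta:=\mathsf E(c)$. By (\ref{defc}) we have $\tilde\beta^{\,p}=\delta\mathsf E(G)$, which is item 2. Reducing modulo $p$, we get $\tilde\beta^{\,p}\equiv\kappa(\delta g)=\beta^p$. Since $\mathbf V$ is reduced, item 1 follows. Finally, the component of weight $p$ of $\mathsf E(G_{ab})$ is
\begin{align*}
w_0(G_{ab})=\sum_i\varphi_a(y_i)\,\frac{\varphi_bx_i-\varphi_ax_i}{p}.
\end{align*}
This lifts the image under $\kappa$ of the cocycle defining $\ob_\theta$. The component of weight $p$ of $\tilde\beta$ is $w_0(c)=p^{-1}\delta w_0(G)$. This proves item 3.
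\end{proof}

\subsection{The first obstruction}
The cocycle $\beta$ is trivial in weights $<p$. So splittings of order $p-1$ always exist, in agreement with \cite{OV}.

\begin{thm}\label{orderp}
A $\theta$-splitting of order $p$ exists if and only if there is $\xi\in H^1(X,V)$ such that $\Bock\big(\kappa(\ob_\theta+F^*\xi)\big)=0$ in $H^2(X,S^pV)$.
\end{thm}

\begin{proof}
We work modulo weights $>p$, so that $\beta=1+\beta_p$. A $1$-cochain $u$ with values in $1+I_V$ factors uniquely as $u=E(u_1)\cdots E(u_p)$, with $u_m$ of weight $m$. The series $E(z+z')$ and $E(z)E(z')$ agree in total degree $<p$. Hence
\begin{align*}
\delta u=\delta E(u_1)\cdot E(\delta u_2)\cdots E(\delta u_p).
\end{align*}
If $\delta u=\beta$, then $u_1$ is a cocycle, so we assume this. For a lift $\tilde u_1$ of $u_1$ we have
\begin{align*}
\delta E(\tilde u_1)=\exp(\delta\tilde u_1)\cdot\big(1+p^{-1}\delta(\tilde u_1^{\,p})\big).
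\end{align*}
The first factor is $1$ modulo $p$, because $\delta\tilde u_1$ is divisible by $p$ and $p^n/n!\in p\Z_{(p)}$ for $n\ge1$. So $\delta u=\beta$ if and only if $\delta u_m=0$ for $m<p$ and
\begin{align*}
\beta_p\equiv p^{-1}\delta(\tilde u_1^{\,p})+\delta u_p\pmod p.
\end{align*}
The cocycle $p^{-1}\delta(\tilde u_1^{\,p})$ represents $\Bock(\kappa(F^*[u_1]))$. We conclude by Lemma \ref{obstruction} and Theorem \ref{cocycle}, taking $\xi=-[u_1]$.
\end{proof}

\begin{thm}\label{positive}
If $H^2(\tilde X,S^{pm}T_{\tilde X})$ is torsion free for every $m\ge1$, then $\dR_X$ is formal.
\end{thm}

\begin{proof}
We take $\tilde V=T_{\tilde X}$ and $\theta=\id$. Let $\gamma$ be a $2$-cocycle with values in $\mathscr U$ such that $\gamma^p=\delta v$. Let $\gamma_l$ be the component of $\gamma-1$ of lowest weight. From $p\log\gamma=\delta\log v$ we get $p\gamma_l=\delta(\log v)_l$. The cochain $(\log v)_l$ has bounded denominators, so the class of $\gamma_l$ is torsion, hence zero. Write $\gamma_l=\delta u_l$. Dividing $\gamma$ by $\delta(1+u_l)$ increases $l$ and preserves the hypothesis on $\gamma$. In the limit we find that $\gamma$ is a coboundary.

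By Theorem \ref{cocycle} this applies to $\tilde\beta$, so $\beta$ is a coboundary. We conclude by Lemma \ref{obstruction} and Theorem \ref{criterion}.
\end{proof}

\begin{exmp}\label{exformal}
The hypothesis of Theorem \ref{positive} holds for curves, where $H^2$ vanishes. It holds for formal abelian schemes, where the tangent bundle is trivial and $H^2(\Oo)$ is free. This gives another proof of the result of \cite{OV} on abelian varieties.
\end{exmp}

\section{Shimura Surfaces and Siegel Modular Varieties}\label{shimura}

In this section we show that the obstruction of Theorem \ref{orderp} is non-zero on quaternionic Shimura surfaces at inert primes. We then pass to $\Aa_{g,N}$.

\subsection{The surfaces}
Let $\mathbf B$ be an indefinite quaternion division algebra over $\Q$, of discriminant $\Delta$. Let $K$ be a real quadratic field, of discriminant $d_K$, in which some prime divisor of $\Delta$ splits. Then $\mathbf B\otimes K$ is still a division algebra. We choose $\mu\in\mathbf B$ with $\mu^2=-\Delta$ and a maximal order $\Lambda_0$ containing $\mu$. The positive involution $x^*:=\mu^{-1}\bar x\mu$ preserves $\Lambda:=\Lambda_0\otimes\Oo_K$.

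For $N\ge3$, let $\Ss$ be the moduli scheme over $\Z[1/(N\Delta d_K),\zeta_N]$ of the following data:
\begin{itemize}
\item[1.] a principally polarized abelian scheme $A$ of dimension $4$, with a symplectic level $N$ structure;
\item[2.] an action of $\Lambda$ on $A$, for which the Rosati involution induces $*$, and $\mathrm{Lie}\,A$ is locally free of rank $2$ over $\Oo_K\otimes\Oo$.
\end{itemize}
This is a PEL moduli problem of type C, taken at primes of good reduction. It is finite over $\Aa_{4,N}$ and smooth of relative dimension $2$; see \cite[\S5]{Kot} and \cite[Chapters 1 and 2]{Lan}.

It is proper by the semistable reduction theorem. Indeed, the division algebra $\mathbf B\otimes K$ has dimension $8$ over $\Q$, so it cannot act on the rational character group of a non-trivial torus of dimension $\le4$. The Hodge line bundle is ample on $\Aa_{4,N}$ \cite[Chapter V]{FC}, so $\Ss$ is projective.

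It is also non-empty. The form $\mathrm{Tr}_{K/\Q}\big(\mathrm{trd}(\mu^{-1}x\bar y)/\sqrt{d_K}\big)$ on $\Lambda$ is alternating and unimodular. We give $\Lambda\otimes\mathbb R=M_2(\mathbb R)^2$ the complex structure defined by right multiplication by $(\pm\mu,\pm\mu)/\sqrt\Delta$. For a suitable choice of the two signs the form is a Riemann form, and we get a complex point of $\Ss$. By properness, every fibre of $\Ss$ is non-empty.

From now on $p\nmid N\Delta$ is \emph{inert} in $K$, $\tilde X$ is a connected component of $\Ss_W$, and $X$ is its special fibre. We always write $\{i,j\}=\{1,2\}$, and we omit the sign $\otimes$ between line bundles.

We have $\Lambda_0\otimes\Z_p=M_2(\Z_p)$, and $*$ is the adjunction for a perfect symmetric bilinear form on $\Z_p^2$. By Morita equivalence, and using the two embeddings $\Oo_K\to W$, we can write
\begin{align}\label{morita}
H^1_{\dR}(A/\tilde X)=\Z_p^2\otimes(H_1\oplus H_2),\qquad \omega_A=\Z_p^2\otimes(\omega_1\oplus\omega_2).
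\end{align}
Here $H_i$ is a bundle of rank two with a connection $\nabla$, and $\omega_i\subset H_i$ is a line subbundle. The polarization gives a perfect alternating pairing on $H_i$, so $H_i/\omega_i=\omega_i^{-1}$. We will use three standard facts.
\begin{itemize}
\item[F1.] The Kodaira--Spencer maps $\omega_i\to\omega_i^{-1}\otimes\Omega^1_{\tilde X}$ induced by $\nabla$ give an isomorphism $\omega_1^2\oplus\omega_2^2\cong\Omega^1_{\tilde X}$. This is Grothendieck--Messing theory; see \cite[\S2.3.5]{Lan}.
\item[F2.] The bundle $\omega_1\omega_2$ is ample, since its square is the Hodge line bundle.
\item[F3.] On $X$, the Verschiebung induces horizontal surjections $\Ver:H_i\to F^*\omega_j=\omega_j^p$, where the target has its canonical connection. Indeed $H^1_{\dR}(A/X)\to F^*\omega_A$ is a horizontal surjection \cite{Oda}, and Frobenius exchanges the two embeddings of $\Oo_K$ because $p$ is inert.
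\end{itemize}

\subsection{The non-ordinary locus}
The restriction of $\Ver$ to $\omega_i$ is the partial Hasse invariant $\Ha_i\in H^0(X,\omega_i^{-1}\omega_j^p)$. Let $Z_i$ be its scheme of zeros.

\begin{lem}\label{curves}
We have:
\begin{itemize}
\item[1.] $Z_i$ is a smooth curve. Each component $P$ is isomorphic to $\mathbb P^1$, with $\deg\omega_i|_P=p$ and $\deg\omega_j|_P=-1$.
\item[2.] $Z_i\neq\emptyset$, $H^0(X,\omega_i^{-2}\omega_j^2)=0$ and $H^1(X,\omega_i^{-1}\omega_j^{-p})=0$.
\item[3.] The class $\Bock(\Ha_i)$ has non-zero restriction to each component of $Z_i$.
\end{itemize}
\end{lem}

\begin{proof}
1. Near a point of $Z_i$, choose a basis $e,e'$ of $H_i$ with $e\in\omega_i$, and a horizontal generator $t$ of $F^*\omega_j$. Write
\begin{align*}
\Ver(e)=ht,\qquad\Ver(e')=h't,\qquad\nabla e=e\otimes\alpha+e'\otimes\alpha'.
\end{align*}
Then $h$ is an equation of $Z_i$. Near the chosen point, $h'$ is a unit by F3, and $\alpha'$ generates $\omega_i^2\subset\Omega^1_X$ by F1. Since $\Ver$ is horizontal, $dh=h\alpha+h'\alpha'$. So $dh$ generates $\omega_i^2$ along $Z_i$. It follows that $Z_i$ is a smooth curve, with $\Omega^1_{Z_i}\cong\omega_j^2|_{Z_i}$.

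Along $Z_i$ we have $\omega_i=\ker\Ver$, and $\ker\Ver\cong\omega_j^{-p}$ because $\det H_i$ is trivial. If $P$ has genus $\gamma$, then $\deg\omega_j|_P=\gamma-1$ and $\deg\omega_i|_P=-p(\gamma-1)$. By F2 the sum of these degrees is positive, so $\gamma=0$.

2. Let $\ell_i$ be the numerical class of $\omega_i$, so that $[Z_i]=p\ell_j-\ell_i$. By item 1 we have $(\ell_i+p\ell_j)\cdot[Z_i]=0$, that is, $\ell_i^2=p^2\ell_j^2$. This holds for both values of $i$. Hence $\ell_1^2=\ell_2^2=0$, and $\ell_1\ell_2>0$ by F2. In particular $\ell_i\cdot[Z_i]>0$, so $Z_i\ne\emptyset$. Next,
\begin{align*}
(p+1)(\ell_i+p\ell_j)=2p\,(\ell_1+\ell_2)+(p-1)[Z_i].
\end{align*}
So $\ell_i+p\ell_j$ is positive on every irreducible curve not contained in $Z_i$, and it is zero on the components of $Z_i$. It is therefore nef, with square $2p\,\ell_1\ell_2>0$. Since
\begin{align*}
(\ell_j-\ell_i)(\ell_i+p\ell_j)=(1-p)\,\ell_1\ell_2<0,
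\end{align*}
the bundle $\omega_i^{-2}\omega_j^2$ has no non-zero sections. The last claim is Raynaud's vanishing theorem \cite[Corollaire 2.8]{DI}: on a smooth projective surface that lifts to $W_2$, we have $H^1(L^{-1})=0$ for every nef line bundle $L$ with $L\cdot L>0$.

3. Suppose that $\Bock(\Ha_i)|_P=0$, and remove from $X$ the other components of $Z_i$. Local lifts of $\Ha_i$ modulo $p^2$ differ on overlaps by $p\,c_{ab}$, where $c$ represents $\Bock(\Ha_i)$. By our assumption we can correct the lifts so that each $c_{ab}$ is a multiple of $\Ha_i$. They then differ by units, and cut out a flat lifting $\tilde P\subset\tilde X\otimes W_2$ of $P$.

The projective line and its line bundles are rigid. So $\tilde P\cong\mathbb P^1_{W_2}$ and $\omega_i|_{\tilde P}\cong\Oo(p)$. We restrict $(H_i,\nabla)$ to $\tilde P$. The induced linear map
\begin{align*}
\Oo(p)=\omega_i\to(H_i/\omega_i)\otimes\Omega^1_{\tilde P}=\Oo(-p-2)
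\end{align*}
is zero, so $\nabla$ induces a connection on $\Oo(p)$. Its connection forms on the two standard charts lie in $W_2[z]\,dz$ and in $z^{-2}W_2[z^{-1}]\,dz$, and they differ by $\pm p\,dz/z$. This forces $p=0$ in $W_2$, which is false.
\end{proof}

\subsection{Non-vanishing of the obstruction}
We apply Section \ref{main} to $\tilde V:=\omega_j^{-2}$ and to the projection $\theta:T_X\to V$ given by F1. We put $M:=F^*V=S^pV=\omega_j^{-2p}$ and $Z:=Z_i$. Then
\begin{align*}
M(Z)=\omega_i^{-1}\omega_j^{-p},\qquad M(2Z)=\omega_i^{-2},\qquad M(2Z)\otimes\Omega^1_X=\Oo_X\oplus\omega_i^{-2}\omega_j^2.
\end{align*}
By Lemma \ref{curves}(2),
\begin{align}\label{vanish}
H^1(X,M(Z))=0,\qquad H^0(X,M(2Z)\otimes\Omega^1_X)=k\cdot\sigma,
\end{align}
where the section $\sigma=(1,0)$ vanishes nowhere. The canonical connection $d$ of $M$ maps $M(Z)$ into $M(2Z)\otimes\Omega^1_X$.

\begin{lem}\label{rigid}
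We have $\ob_\theta\neq0$, and $H^1(X,\omega_1^{-2})=H^1(X,\omega_2^{-2})=0$.
\end{lem}

\begin{proof}
The part of weight one of Theorem \ref{cocycle} gives closed sections $\alpha_a$ of $M\otimes\Omega^1_X$, and a cocycle $h_{ab}$ representing $\ob_\theta$, such that
\begin{align*}
C(\alpha_a)=\theta,\qquad\alpha_b-\alpha_a=dh_{ab}.
\end{align*}
By (\ref{vanish}) we can write $h_{ab}=r_b-r_a$, where the $r_a$ are sections of $M(Z)$. The forms $\alpha_a-dr_a$ glue to a global section $\lambda\sigma$, with $\lambda\in k$. Outside $Z$ this form is closed and $C(\lambda\sigma)=\theta\neq0$. Hence $\lambda\ne0$, and $\sigma$ is not locally exact on $X\setminus Z$.

If $\ob_\theta$ were zero, we could take the $r_a$ in $M$. Then $\lambda\sigma$, as a section of $M(2Z)\otimes\Omega^1_X$, would vanish on $Z\neq\emptyset$. This is impossible.

Now let $\xi_{ab}$ be a cocycle with values in $V$. As before, $F^*\xi_{ab}=r'_b-r'_a$ for sections $r'_a$ of $M(Z)$. The $F^*\xi_{ab}$ are horizontal, so the forms $dr'_a$ glue to a multiple of $\sigma$. This multiple is locally exact outside $Z$, so it is zero. By Cartier descent, $r'_a=F^*\xi_a$ for a section $\xi_a$ of $V$ on $U_a\setminus Z$. The order of $F^*\xi_a$ along a component of $Z$ is a multiple of $p$, and it is at least $-1$. So $\xi_a$ is regular on $U_a$, and $\xi_{ab}=\xi_b-\xi_a$. This proves that $H^1(X,\omega_j^{-2})=0$, for either value of $j$.
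\end{proof}

\begin{lem}\label{injective}
The map $\Bock:H^1(X,M)\to H^2(X,M)$ is injective.
\end{lem}

\begin{proof}
Let $e\in H^1(X,M)$ satisfy $\Bock(e)=0$. We denote by $\partial$ the connecting maps of
\begin{align*}
0\to M\xrightarrow{\Ha_i}M(Z)\to M(Z)|_Z\to0
\end{align*}
and of its twist by $\Oo_X(Z)$. By (\ref{vanish}) we have $\Ha_i\cdot e=0$, so $e=\partial s$ for some $s\in H^0(Z,M(Z)|_Z)$. The Leibniz rule for the Bockstein map gives
\begin{align*}
0=\Bock(\Ha_i\cdot e)=\Bock(\Ha_i)\cup e=\pm\,\partial\big(\Bock(\Ha_i)|_Z\cdot s\big)
\end{align*}
in $H^2(X,M(Z))$. The map $\partial:H^1(Z,M(2Z)|_Z)\to H^2(X,M(Z))$ is injective, because $H^1(X,M(2Z))=H^1(X,\omega_i^{-2})=0$ by Lemma \ref{rigid}. Thus $\Bock(\Ha_i)|_Z\cdot s=0$.

By Lemma \ref{curves}(1), the bundle $M(Z)$ is trivial on each component $P$ of $Z$, so $s|_P$ is a constant. By Lemma \ref{curves}(3) this constant is zero. Hence $e=0$.
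\end{proof}

\begin{thm}\label{surface}
Let $p\nmid N\Delta$ be inert in $K$, and let $X$ be a connected component of a geometric fibre of $\Ss$ in characteristic $p$. Then $X$ has no $\theta$-splitting of order $p$. Consequently $\Dd_X$ does not split on the $p$-th infinitesimal neighbourhood of the zero section, and $\dR_X$ is not formal.
\end{thm}

\begin{proof}
Since $V$ is a line bundle, $\kappa:F^*V\to S^pV$ is an isomorphism. By Lemmas \ref{rigid} and \ref{injective}, we have $H^1(X,V)=0$ and $\Bock(\ob_\theta)\neq0$. So Theorem \ref{orderp} gives the first claim. By Lemma \ref{functorial}, applied to the identity of $X$, there is no $\id$-splitting of order $p$. The rest follows from Remark \ref{azumaya} and Theorem \ref{criterion}.
\end{proof}

\begin{exmp}
Take $\Delta=6$, $N=3$ and $K=\Q(\sqrt{13})$, in which $3$ splits. The de Rham algebra of the surface $\Ss$ is not formal modulo any prime $p>3$ which is a non-square modulo $13$.
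\end{exmp}

\subsection{Siegel modular varieties}
A single surface only accounts for the primes which are inert in $K$. However, all of these surfaces map to the same Siegel modular variety.

\begin{thm}\label{siegel}
Let $g\ge4$ and $N\ge3$, and let $Y$ be a geometric fibre of $\Aa_{g,N}$ in any characteristic $p\nmid N$. Then $\Dd_Y$ does not split on the $p$-th infinitesimal neighbourhood of the zero section, and $\dR_Y$ is not formal.
\end{thm}

\begin{proof}
We choose $\mathbf B$ with $p\nmid\Delta$. We then choose a real quadratic field $K$ in which $p$ is inert and some prime divisor of $\Delta$ splits. Let $X$ be as in Theorem \ref{surface}. We fix a principally polarized abelian variety $A_0$ over $k$, of dimension $g-4$, with a level structure. The family $A\times A_0$ defines a morphism $f:X\to Y$.

We have $f^*\Omega^1_Y=S^2\omega_{A\times A_0}$, and the map $f^*\Omega^1_Y\to\Omega^1_X$ is the Kodaira--Spencer map \cite[Chapter III]{FC}. In terms of (\ref{morita}), for $v,v'\in\Z_p^2$ and a local section $e$ of $\omega_j$, this map is given by
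\begin{align*}
(v\otimes e)(v'\otimes e)\mapsto(v,v')\,e^{\otimes2}\in\omega_j^2\subset\Omega^1_X.
\end{align*}
Choosing $v,v'$ with $(v,v')=1$, we see that the inclusion $\omega_j^2\subset\Omega^1_X$ factors through $f^*\Omega^1_Y$. Dually, $\theta=u\circ df$ for some $u:f^*T_Y\to V$.

By Lemma \ref{functorial}, an $\id$-splitting of order $p$ on $Y$ would give a $\theta$-splitting of order $p$ on $X$. This contradicts Theorem \ref{surface}. We conclude by Remark \ref{azumaya} and Theorem \ref{criterion}.
\end{proof}

\begin{cor}\label{compact}
There is a smooth projective scheme over $\Z[1/3,\zeta_3]$, with geometrically connected fibres of dimension $10$, such that no geometric fibre of positive characteristic has a formal de Rham algebra.
\end{cor}

\begin{proof}
Take a smooth projective toroidal compactification of $\Aa_{4,3}$ \cite[Chapters IV and V]{FC}. Formality passes to open subsets, so Theorem \ref{siegel} applies.
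\end{proof}

\begin{rem}
Our results concern the sheaf of algebras $\dR_X$. They make no claim about formality of the $k$-algebra $R\Gamma(X,\Omega^\bullet_X)$. We have also not treated the surfaces $\Ss$ at the primes which split in $K$, where Lemma \ref{curves} does not apply.
\end{rem}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{transfer}]
The map $f$ preserves Maurer--Cartan elements, which gives one implication. For the other, let $y$ be a Maurer--Cartan element of $\mathsf Q$. Suppose that we have an element $x\in\mathsf P$ of degree one such that
\begin{align}\label{induction}
dx+x^2\equiv0,\qquad f(x)\equiv y\qquad\text{modulo weights }\ge m.
\end{align}
For $m=1$ we can take $x=0$. Put $\rho:=dx+x^2$. Let $o\in\mathsf P_m$ and $e\in\mathsf Q_m$ be the components of weight $m$ of $\rho$ and of $f(x)-y$.

From $d\rho=\rho x-x\rho$ we get $do=0$. From $f(\rho)=d(f(x)-y)+f(x)^2-y^2$ we get $f(o)=de$. The cone of $\mathsf P_m\to\mathsf Q_m$ is acyclic. So there are $z\in\mathsf P_m$ of degree one and $v\in\mathsf Q_m$ of degree zero with
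\begin{align*}
o=dz,\qquad e=f(z)+dv.
\end{align*}
We replace $x$ by $x-z$, and $y$ by
\begin{align*}
(1+v)^{-1}y\,(1+v)+(1+v)^{-1}dv.
\end{align*}
The new $y$ is a Maurer--Cartan element, and it equals $y+dv$ modulo weights $>m$. In particular it has the same leading class. Now (\ref{induction}) holds for $m+1$. The successive elements $x$ converge to a Maurer--Cartan element of $\mathsf P$, whose leading class is mapped to that of $y$.
\end{proof}

\end{document}
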